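\documentclass[12pt,a4paper]{amsart}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\pp}{{\mathbf p}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}
\newtheorem{example}{Example}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\begin{document}

\title[Non-rigidity in higher genus]{Non-rigidity of generalized interval exchange transformations in higher genus}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The rigidity problem asks whether a smooth minimal generalized interval exchange transformation with a typical language is determined, up to $C^1$ conjugacy, by this language and by its boundary invariant. We show that in every genus $g\geq 2$ the answer is negative as soon as the mean nonlinearity is not zero. For almost every standard interval exchange transformation and every such boundary, we build a continuum of minimal piecewise M\"obius transformations with this language and this boundary, whose mutual conjugacies are singular and not quasi-symmetric. Together with theorems of Ghazouani--Ulcigrai and Berk--Trujillo, this shows that for four or five intervals in genus two, rigidity holds if and only if the mean nonlinearity is zero.
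\end{abstract}
\maketitle

Generalized interval exchange transformations are obtained from the standard ones, the piecewise translations of \cite{kea} \cite{rau}, by allowing any increasing homeomorphisms as branches. They are first return maps of flows on surfaces, and those of genus one include the circle homeomorphisms. Ferenczi, Hubert and Zamboni \cite{fhz} characterized their languages, with the conjugacy problem between standard, affine and generalized transformations as a motivation. For minimal maps, they show that all these classes have the same languages: the language sees the topological conjugacy class and nothing more. What must be added to it to get the smooth conjugacy class?

One invariant has to be added in any case, the {\em boundary} of Marmi, Moussa and Yoccoz \cite{mmy12}. This is a finite vector which collects the jumps of $\log Df$ at each singularity of the underlying surface; the sum of its coordinates is the opposite of the {\em mean nonlinearity} $\int D\log Df$. The {\em rigidity problem} asks whether, for almost every language, two smooth enough minimal maps with this language and the same boundary are $C^1$ conjugate. The answer is known to be positive
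\begin{itemize}
\item for circle diffeomorphisms, by Herman \cite{her};
\item for circle maps with one break, whose mean nonlinearity is never zero, by Khanin, Koci\'c and Mazzeo \cite{kkm};
\item for circle maps with several breaks and zero mean nonlinearity, by Berk and Trujillo \cite{bt}, after Cunha and Smania \cite{cs};
\item in genus two with four or five intervals, by Ghazouani and Ulcigrai \cite{gu} when the boundary is zero (a conjecture of \cite{mmy12}), and by \cite{bt} when the mean nonlinearity is zero.
\end{itemize}
The counter-examples of Khanin and Koci\'c \cite{kk}, with one break, concern a null set of rotation numbers; non-rigidity in other classes of systems is discussed in \cite{mpw}. When the mean nonlinearity is not zero, the natural models are piecewise M\"obius maps instead of piecewise affine ones \cite{cs} \cite{gk}. Renormalization with several breaks is the subject of the recent preprints \cite{ggy1} \cite{tep}, see also \cite{ggy2} for analytic interval exchange transformations. We know of no earlier result deciding the rigidity problem for non-zero mean nonlinearity in genus at least two.\\

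In the present paper we decide it, in the negative, for all combinatorics and all boundaries. Let $T$ be a Lebesgue-typical standard interval exchange transformation of genus $g\geq2$, and let $\theta$ be any boundary with non-zero sum.
\begin{itemize}
\item By Theorem \ref{main}, there is a continuum of piecewise M\"obius transformations, all topologically conjugate to $T$ and with boundary $\theta$, such that the conjugacy between any two of them is singular and not quasi-symmetric. Their renormalizations do not approach each other.
\item This includes the surfaces with only one singularity, so the theorem of \cite{kkm} has no analogue in higher genus (Example \ref{ex}).
\item By Remark \ref{small}, these maps are arbitrarily close to $T$ when $\theta$ is small.
\item By Corollary \ref{two}, for four or five intervals in genus two, rigidity holds exactly when the mean nonlinearity is zero.
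\end{itemize}

The reason is the following. Infinitely often along the induction, $T$ shows two long cylinders whose core curves are independent in homology (Section \ref{scyl}). If the nonlinearity is concentrated in one of them, the lengths of the iterates of an interval grow and then decay exponentially across this cylinder, while they stay bounded across the other. Then almost all the Lebesgue measure, and hence almost all the nonlinearity, lies in the first cylinder. So each of the two choices sustains itself, and we show that they can be made independently at infinitely many scales.

In higher genus, smooth maps may have wandering intervals \cite{mmy10}, so even the existence of one minimal map with given language and boundary needs a proof. We build the conjugacy to $T$ directly. Its distribution is a conformal measure, in the spirit of \cite{dy}, which we get from weights on finite orbits through Brouwer's theorem (Section \ref{sproj}). The slopes are adjusted by a correction in the unstable space of the Kontsevich--Zorich cocycle; this idea is due to \cite{mmy05}, and is close to the shadowing of \cite{gu}. Exponential scalings inside one long cylinder are familiar for circle maps with a break, see \cite{kk} \cite{kkm}.

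\section{Interval exchange transformations}
\subsection{Usual definitions}

Let $\A$ be an alphabet of $d$ letters. A {\em generalized interval exchange transformation} is a bijection $f$ of $I=[0,1)$, given with a partition into intervals $I_e$, $e\in\A$, closed on the left and open on the right, on each of which $f$ is continuous and increasing. As in \cite{fhz}, the positions of the $I_e$ and of the $fI_e$ define two orders $<_D$ and $<_A$ on $\A$. The pair $\pi=(<_D,<_A)$ is always supposed irreducible. The {\em language} $L(f)$ is generated by the codings of the orbits by the $I_e$.

We say that $f$ is {\em of class $C^r$} if each branch extends to a $C^r$ diffeomorphism between closed intervals, {\em projective} if these diffeomorphisms are M\"obius maps, and {\em standard} if they are translations. A {\em conjugacy} from $f$ to $f'$ is an increasing homeomorphism $h$ of $I$ which matches the defining intervals and satisfies $h\circ f=f'\circ h$. It preserves the language. If $f$ is minimal it is unique, as it is prescribed on the orbit of $0$.\\

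A standard transformation $T=(\pi,\lambda)$ is given by $\pi$ and the lengths $\lambda_e=|I_e|$. We identify $\R^\A$ with the functions which are constant on each $I_e$. For $e\in\A$, let $r_e\in\R^\A$ be given by
$$r_e(e')=\one_{\{e'<_Ae\}}-\one_{\{e'<_De\}}.$$
Then $T$ is the translation by $\delta_e=r_e\cdot\lambda$ on $I_e$. The matrix with rows $r_e$ is antisymmetric. These rows span a space $H=H(\pi)$ of dimension $2g$, where $g$ is the {\em genus}, and the formula $\langle r_e,v\rangle=v_e$ defines a symplectic form on $H$.

Let $\mathcal C(T)$ be the space of functions which are continuous and of bounded variation on each $I_e$. We denote by $\Var\varphi$ the sum of the $d$ variations, by $\omega(\varphi)\in\R^\A$ the vector of values at the left ends of the $I_e$, and by $S_N\varphi=\sum_{i<N}\varphi\circ T^i$ the Birkhoff sums.

\begin{definition}
We link the right end of $I_e$ to the left end of $I_{e'}$ whenever $e'$ is the successor of $e$ for one of the two orders. We also link the left ends of the two intervals which are first for $<_D$ and for $<_A$, and the right ends of the two which are last. The classes of ends so generated are the {\em singularities}.

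The {\em boundary} $\partial\varphi$ is the vector whose coordinate at a singularity is the sum of the limits of $\varphi$ at the left ends in this class, minus the sum of its limits at the right ends in this class. The {\em boundary of} a map $f$ of class $C^1$ is $\partial\log Df$.
\end{definition}

Up to a sign this is the operator of \cite{mmy12}, Section 3. It is proved there that $\partial$ maps $\R^\A$ onto the vectors of sum zero, with kernel $H$. We put
$$[\varphi]=\Var\varphi+|\partial\varphi|,\qquad \|\varphi\|=\sup|\varphi|+\Var\varphi .$$
As $\partial\omega(\varphi)=\partial\varphi+O(\Var\varphi)$, we have
\begin{equation}\label{nearH}
\dist(\omega(\varphi),H)=O([\varphi]),
\end{equation}
with a constant depending only on $d$.

\subsection{Induction}

We use the Rauzy--Veech induction \cite{rau} \cite{vee}, for which we refer to \cite{yoc}. Almost every $T$ is minimal and uniquely ergodic, and the induction gives first return maps $T_n=(\pi_n,\lambda^{(n)})$ on intervals $I^{(n)}$ with left end $0$. The return time on the defining interval $I^{(n)}_e$ is $h^{(n)}_e$. The {\em tower} over $E\subset I^{(n)}_e$ is
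$$\widehat E=\bigcup_{0\leq i<h^{(n)}_e}T^iE .$$
The towers over the $I^{(n)}_e$ partition $I$.

For $n\leq n'$, the $(e,e')$ entry of the matrix $B(n,n')$ counts the visits of $I^{(n')}_e$ to $I^{(n)}_{e'}$ before its return to $I^{(n')}$. This matrix depends only on the path $\pp$ followed in the Rauzy diagram, and is also written $B_\pp$. It maps $H(\pi_n)$ symplectically onto $H(\pi_{n'})$, and $\lambda^{(n)}={}^tB(n,n')\lambda^{(n')}$. We write $\|B\|$ for the sum of the entries of $B$.

The {\em special Birkhoff sum} $\varphi_n\in\mathcal C(T_n)$ is $S_{h^{(n)}_e}\varphi$ on $I^{(n)}_e$. It has the same boundary as $\varphi$, up to a relabelling of the singularities \cite{mmy12}. The levels of the towers are disjoint intervals, each contained in a defining interval of $T$. Thus $\Var\varphi_n\leq\Var\varphi$, and
\begin{gather}
|S_i\varphi(x)-S_i\varphi(x')|\leq\Var\varphi\qquad(x,x'\in I^{(n)}_e,\ i\leq h^{(n)}_e),\label{distortion}\\
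|\omega(\varphi_{n'})-B(n,n')\omega(\varphi_n)|\leq\|B(n,n')\|\Var\varphi.\label{pseudo}
\end{gather}

We shall need the following three classical results.
\begin{enumerate}
\item[(F1)] \cite{vee} \cite{yoc} The induction has an invertible extension acting on triples $(\pi,\lambda,\tau)$. Here $\tau$ lies in an open cone $\mathcal T(\pi)$ and is transformed by the same matrices as $\lambda$; both vectors are taken up to scaling. The future path depends only on $(\pi,\lambda)$, and the past path only on $(\pi,\tau)$. On each Rauzy class, this extension is conservative and ergodic for the Lebesgue measure class.

\item[(F2)] \cite{zor} \cite{for} \cite{av} Call {\em Zorich times} those where the type of the arrows changes. The cocycle $B$ taken between Zorich times is integrable for a finite ergodic measure in the Lebesgue class, and has no zero Lyapunov exponent on $H$. Thus almost everywhere there is an invariant splitting $H=S\oplus U$ into a stable and an unstable space. Both are Lagrangian, $S=S(\pi,\lambda)$ and $U=U(\pi,\tau)$. At the $j$-th Zorich time, for $j$ large, all the return times lie between $e^{cj}$ and $e^{Cj}$, for constants $c,C>0$.

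\item[(F3)] (\cite{av}, Sections 4 and 5.) If $V$ is a Lagrangian subspace of $H(\pi)$ and $V'$ is any subspace of dimension $g$, there is a loop $\pp$ at $\pi$ such that $B_\pp V\cap V'=\{0\}$.
\end{enumerate}

\subsection{Tame functions}

\begin{definition}
A bounded function $\varphi$ is {\em tame} for $T$ if $\sup|S_N\varphi|=O(N^\epsilon)$ for every $\epsilon>0$.
\end{definition}

Tameness is preserved by adding the coboundary of a bounded function. It is also preserved by passing to a first return map with bounded return time, the function being replaced by its sum until the first return. The next lemma is a version of the correction of \cite{mmy05}, in which we separate what depends on the future from what depends on the past.

\begin{lemma}\label{corr}
There are measurable functions $K^+(\pi,\lambda)$ and $K^-(\pi,\tau)$, finite almost everywhere, such that the following holds for almost every $(\pi,\lambda,\tau)$ and every $\varphi\in\mathcal C(T)$.
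\begin{itemize}
\item[$(i)$] There is a unique $\chi(\varphi)\in U$ such that $\varphi+\chi(\varphi)$ is tame. The map $\chi$ is linear, and bounded for the norm $\|\cdot\|$.
\item[$(ii)$] If $\varphi$ is tame, then $\dist(\omega(\varphi),S)\leq K^+(\pi,\lambda)[\varphi]$.
\item[$(iii)$] We have $\dist(\omega(\varphi_n),U(\pi_n,\tau_n))\leq K^-(\pi_n,\tau_n)[\varphi]+\epsilon_n\|\varphi\|$, where $\epsilon_n\to0$ does not depend on $\varphi$.
\end{itemize}
\end{lemma}
{\bf Proof}\\
Let $t_0=0$, let $t_1<t_2<\cdots$ be the positive Zorich times, and let $Z_j=B(t_j,t_{j+1})$. By (F2) and Oseledets' theorem, $\|Z_j\|$ and the norms of the projections on $S$ and $U$ at time $t_j$ are $e^{o(j)}$. Moreover there is $c>0$ such that, for every $\epsilon>0$ and $i\leq j$, the norms of $B(t_i,t_j)$ on $S$ and of its inverse on $U$ are $O(e^{-c(j-i)+\epsilon j})$.

Let $v_j$ be the orthogonal projection of $\omega(\varphi_{t_j})$ on $H(\pi_{t_j})$. By (\ref{nearH}) and (\ref{pseudo}),
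\begin{equation}\label{rec}
v_{j+1}=Z_jv_j+b_j,\qquad |b_j|\leq C_0\|Z_j\|[\varphi],
\end{equation}
where $C_0$ depends only on $d$. Denoting by exponents the components in $S\oplus U$, we put
$$\chi(\varphi)=-v_0^U-\sum_{j\geq0}B(0,t_{j+1})^{-1}b_j^U .$$
The series converges and defines a bounded linear map. Adding $\chi(\varphi)$ to $\varphi$ does not change the $b_j$, and after this addition
$$v_j^U=-\sum_{i\geq j}B(t_j,t_{i+1})^{-1}b_i^U,\qquad v_j^S=B(0,t_j)v_0^S+\sum_{i<j}B(t_{i+1},t_j)b_i^S .$$
Both are $e^{o(j)}$, hence so are the special Birkhoff sums of order $t_j$. Cutting an orbit at its closest approach to $0$, we write a Birkhoff sum of length $N$ as a sum of at most $2\|Z_j\|$ special sums of order $t_j$ for each $j=O(\log N)$, see \cite{mmy05}. Thus $\varphi+\chi(\varphi)$ is tame. A non-zero vector of $U$ is not tame, as its special sums grow exponentially in $j$ and have length at most $e^{Cj}$. This proves $(i)$.

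If $\varphi$ is tame then $\chi(\varphi)=0$, so $v_0=-\sum_jB(0,t_{j+1})^{-1}b_j$ modulo $S$. Enlarging $C_0$ so that it is also a constant for (\ref{nearH}), we get $(ii)$ with
$$K^+=C_0+C_0\sum_{j\geq0}\|B(0,t_{j+1})^{-1}\|_{H/S}\,\|Z_j\|,$$
where the index denotes the operator norm on the quotient. This depends only on the future.

Let $s_0=0$, let $s_1>s_2>\cdots$ be the negative Zorich times, and put
$$K^-=C_0+C_0\sum_{i\geq0}\|B(s_i,0)\|_{H/U}\,\|B(s_{i+1},s_i)\| .$$
This depends only on the past, and is finite because all the exponents on $H/U$ are negative. Now we cut $[0,n]$ at the Zorich times, apply (\ref{rec}) to each piece, and add the results modulo $U$. As a part of a Zorich step has a smaller matrix than the whole step, the errors contribute at most $K^-(\pi_n,\tau_n)[\varphi]$. The initial vector contributes at most $\|B(0,n)\|_{H/U}|v_0|$, and $\|B(0,n)\|_{H/U}\to0$. This proves $(iii)$.\qed\\

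\section{Two cylinders}\label{scyl}

From now on we work in a Rauzy class of genus $g\geq2$.

\subsection{Twisted transformations}

\begin{lemma}\label{perm}
The class contains a pair $\pi_*$ with two letters $\alpha$, $\beta$ such that $\alpha$ is first for $<_D$, $r_\alpha(\beta)=0$, the vectors $r_\alpha$ and $r_\beta$ are linearly independent, and the open cone
$$\mathcal D=\{\lambda\in\R_+^\A:\ 0<\delta_\alpha<\lambda_\alpha,\ 0<\delta_\beta<\lambda_\beta\}$$
is not empty.
\end{lemma}
{\bf Proof}\\
By \cite{rau}, the class contains a pair whose orders $<_D$ and $<_A$ list the letters as $\alpha w\gamma$ and $\gamma w'\alpha$, for two words $w$ and $w'$. One step of the induction, won by $\gamma$, gives the lists $\alpha w\gamma$ and $\gamma\alpha w'$. This is $\pi_*$. Here $r_\alpha$ is the indicator of $\gamma$.

If $w=w'$, the rows span a space of dimension two and $g=1$. So there are two letters $\beta$ and $e$ of $w$ with $r_\beta(e)\neq0$, and $r_\beta$ is not a multiple of $r_\alpha$. As $r_\beta(\gamma)=1$, both $\delta_\alpha$ and $\delta_\beta$ are positive when $\lambda_\gamma$ is large. They do not depend on $\lambda_\alpha$ and $\lambda_\beta$, which can then be taken larger still.\qed\\

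\begin{definition}\label{twist}
For $\lambda'\in\mathcal D$ and $k\geq3$, we define $\lambda'[k]$ by adding $(k-1)\delta_\xi$ to $\lambda'_\xi$, for $\xi=\alpha$ and $\xi=\beta$. This linear operation is invertible, and does not change $\delta_\alpha$ and $\delta_\beta$.

For the transformation $(\pi_*,\lambda'[k])$ and $\xi\in\{\alpha,\beta\}$, let $y_0^\xi$ be the left end of $I_\xi$, and $y_j^\xi=y_0^\xi+j\delta_\xi$. The {\em steps} are the intervals $E_j^\xi=[y_j^\xi,y_{j+1}^\xi)$, $0\leq j<k$. Their union is the {\em cylinder} $C^\xi$, and the {\em middle step} $M^\xi$ is the one of index $\lfloor k/2\rfloor-1$. We denote by $I'$ the complement of $[y_1^\alpha,y_k^\alpha)\cup[y_1^\beta,y_k^\beta)$.
\end{definition}

The point $y_k^\xi$ lies in $I_\xi$, and each step but the last is sent onto the next one. The removed interval $[y_1^\xi,y_k^\xi)$ lies both in $I_\xi$ and in its image. Hence, once the two gaps are closed, the first return map to $I'$ is $T'=(\pi_*,\lambda')$. The return time is $k$ on $E_0^\alpha$ and $E_0^\beta$, and $1$ elsewhere. We identify $I'$ with the domain of $T'$.

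\subsection{Good times}

Let $\Gamma$ be the plane spanned by $r_\alpha$ and $r_\beta$. It is isotropic, and its symplectic orthogonal is $\Gamma^\perp=\{v\in H: v_\alpha=v_\beta=0\}$. If $U$ is Lagrangian and $U\cap\Gamma=\{0\}$, then $U+\Gamma^\perp=H$. Thus $U\cap\Gamma^\perp$ has dimension $g-2$, and
$$\widetilde U=(U\cap\Gamma^\perp)\oplus\Gamma$$
is Lagrangian. We call a pair $(U,S)$ of Lagrangian subspaces {\em transverse} if $U\cap\Gamma=\{0\}$ and $\widetilde U\cap S=\{0\}$. This is an open condition.

\begin{lemma}\label{sets}
There are cones $P\subset\mathcal T(\pi_*)$ and $F\subset\mathcal D$ of positive measure, and integers $K_0$, $\ell$, $R$, such that
\begin{itemize}
\item the pairs $(U(\pi_*,\tau),S(\pi_*,\lambda'))$, for $\tau\in P$ and $\lambda'\in F$, lie in a compact set of transverse pairs;
\item for $\tau\in P$ we have $K^-(\pi_*,\tau)\leq K_0$, and the last $\ell$ arrows of the past form a fixed path with a positive matrix;
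\item for $\lambda'\in F$, Lemma \ref{corr}$(ii)$ holds for $T'=(\pi_*,\lambda')$ with $K^+\leq K_0$, and any $R$ consecutive points of an orbit of $T'$ meet $E_0^\alpha$, $E_0^\beta$ and every defining interval.
\end{itemize}
\end{lemma}
{\bf Proof}\\
The support of the law of $U(\pi_*,\tau)$ is sent into itself by $B_\pp$ for each loop $\pp$ at $\pi_*$, since any past can be continued by $\pp$. As $\dim\Gamma\leq g$, (F3) gives an element $U_1$ of this support with $U_1\cap\Gamma=\{0\}$.

Let $\pp_0$ be a loop at $\pi_*$ such that all the length vectors whose path begins with $\pp_0$ lie in $\mathcal D$. A long enough initial loop of the path of a typical point of $\mathcal D$ will do, by unique ergodicity. Let $S_0$ be in the support of the law of $S(\pi_*,\lambda)$. By (F3) there is a loop $\pp$ with $B_\pp B_{\pp_0}\widetilde U_1\cap S_0=\{0\}$. Then $S_1=(B_\pp B_{\pp_0})^{-1}S_0$ is in the support of the law of $S$ on $\mathcal D$, and $(U_1,S_1)$ is transverse.

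The preimages of small compact neighbourhoods of $U_1$ and $S_1$ have positive measure and satisfy the first item. Almost every point of them satisfies the other two items for some integers and some finite path, the existence of $R$ coming from minimality. There are countably many possibilities, so we conclude by passing to subsets.\qed\\

\begin{proposition}\label{good}
For every $\pi$ in the class and almost every $\lambda$, there are $\tau$, for which Lemma \ref{corr} holds, and times $\ell\leq n_3<n_4<\cdots$ such that
\begin{itemize}
\item[$(i)$] $\pi_{n_k}=\pi_*$, $\tau_{n_k}\in P$, and $\lambda^{(n_k)}=\lambda'[k]$ for some $\lambda'\in F$;
\item[$(ii)$] if $M_k^\xi$ denotes a middle step of $T_{n_k}$, then for any letters $\xi_3,\ldots,\xi_K$ in $\{\alpha,\beta\}$ the intersection of the towers $\widehat M_k^{\xi_k}$, $3\leq k\leq K$, contains an open interval.
\end{itemize}
\end{proposition}
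{\bf Proof}\\
For each $k$, condition $(i)$ describes a set of positive measure. By (F1), almost every orbit visits it infinitely often. Suppose $n_3,\ldots,n_K$ are chosen, and fix an open interval in each of the finitely many intersections of $(ii)$. By minimality, every long enough piece of orbit meets all these intervals. It is then enough to take $n_{K+1}$ so large that all the return times exceed this length.\qed\\

We call $n_k$ the $k$-th {\em good time}. The objects of Definition \ref{twist} for $T_{n_k}$ receive an index $k$ when necessary.

\section{Birkhoff sums at good times}\label{sbir}

We fix $T$, $\tau$ and the good times as in Proposition \ref{good}. We fix also a vector $\theta$, indexed by the singularities, whose sum $\Theta$ is positive. The letters $C$, $c$, $c_i$ denote positive constants which depend only on these data, and $A\asymp A'$ means $C^{-1}A\leq A'\leq CA$. In particular, {\em constants never depend on $k$, nor on the measure $\nu$ below}.

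For a non-atomic probability measure $\nu$ on $I$, let $\psi_\nu(x)=-\Theta\,\nu[0,x]$. The boundary of $\psi_\nu$ does not depend on $\nu$, and has sum $\Theta$. So we can choose $\omega^0\in\R^\A$, depending linearly on $\theta$, such that $\partial(\psi_\nu+\omega^0)=\theta$. We put
$$\varphi^\nu=\psi_\nu+\omega^0+\chi(\psi_\nu+\omega^0).$$
This function is tame, has boundary $\theta$, and differs from $\psi_\nu$ by an element of $\R^\A$. It depends affinely on $\nu$, and $\|\varphi^\nu\|\leq C$.

In this section we write $\varphi=\varphi^\nu$ and $n=n_k$. We denote by $\varphi'$ the sum of $\varphi$ until the first return to $I'$. For $x\in I_e^{(n)}$, we put
$$W(x)=\sum_{0\leq i<h_e^{(n)}}\exp S_i\varphi(x).$$

\begin{lemma}\label{bound}
For all large $k$ and all $\nu$, we have $|\varphi_n|\leq C$ on $I^{(n)}$, $|\varphi'|\leq C$ on $I'$, and $W(x)\asymp W(x')$ for all $x,x'\in I^{(n)}$.
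\end{lemma}
{\bf Proof}\\
Let $\omega=\omega(\varphi_n)$ and, for $\xi\in\{\alpha,\beta\}$, let $\sigma_\xi=\sum_{j=1}^{k-1}\varphi_n(y_j^\xi)$. On $E_0^\xi$ we have $\varphi'(x)=\sum_{j<k}\varphi_n(x+j\delta_\xi)$, and elsewhere $\varphi'=\varphi_n$. Put
$$\psi=\varphi'-\sigma_\alpha\one_{E_0^\alpha}-\sigma_\beta\one_{E_0^\beta}.$$
On $E_0^\xi$, this function is continuous and non-increasing, and goes from $\varphi_n(y_0^\xi)$ to $\varphi_n(y_k^\xi)$. So $\psi$ is continuous and non-increasing on each defining interval of $T'$, with the same limits at the ends as $\varphi_n$. Hence $\psi\in\mathcal C(T')$, $\omega(\psi)=\omega$ and $[\psi]\leq[\varphi]$.

In the domain of $T'$ we have $E_0^\xi=[y,T'y)$, where $y$ is the left end of the interval of letter $\xi$. If $G$ is the indicator of $[0,T'y)$, then $G\circ T'$ is the indicator of the intervals of letters $e<_A\xi$. Therefore
$$\one_{E_0^\xi}=r_\xi+G-G\circ T'.$$
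As $\varphi'$ is tame for $T'$, so is $\psi+\sigma_\alpha r_\alpha+\sigma_\beta r_\beta$. Adding a vector of $H$ does not change $[\psi]$. So Lemma \ref{corr}$(ii)$, applied to $T'$, gives
$$\dist(\omega+\sigma_\alpha r_\alpha+\sigma_\beta r_\beta,\,S)\leq C,\qquad S=S(\pi_*,\lambda').$$
Lemma \ref{corr}$(iii)$, applied to $T$, gives for large $k$ a vector $v$ in $U=U(\pi_*,\tau_n)$ with $|\omega-v|\leq C$. Finally $|\sigma_\xi/(k-1)-\omega_\xi|\leq\Var\varphi_n\leq\Theta$.

Consider the linear maps $Q_t:U\times\R^2\to(H/S)\times\R^2$ defined by
$$Q_t(v,\sigma_\alpha,\sigma_\beta)=(v+\sigma_\alpha r_\alpha+\sigma_\beta r_\beta \bmod S,\ v_\alpha-t\sigma_\alpha,\ v_\beta-t\sigma_\beta).$$
Our estimates say that $|Q_t(v,\sigma_\alpha,\sigma_\beta)|\leq C$ for $t=1/(k-1)$. Since $(U,S)$ is transverse and $r_\alpha$, $r_\beta$ are independent, $Q_0$ is injective. By the compactness in Lemma \ref{sets}, $|Q_tz|\geq c|z|$ for all $z$ and all small $t$, uniformly. Thus $v$, $\sigma_\alpha$, $\sigma_\beta$ and $\omega$ are bounded, which proves the first two assertions.

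The matrix $B(n-\ell,n)$ is fixed and invertible, so by (\ref{pseudo}) the function $\varphi_{n-\ell}$ is bounded too. Let $W^-$ be the analogue of $W$ at time $n-\ell$. By (\ref{distortion}), it is comparable to a constant $W^-_e$ on each $I_e^{(n-\ell)}$. The tower over $x\in I^{(n)}$ is made of a bounded number of towers of order $n-\ell$, and by positivity of the matrix every letter occurs. The Birkhoff sums from $x$ to the bases of these towers are bounded. Hence $W(x)\asymp\sum_eW_e^-$.\qed\\

The following consequence will play the role of the Denjoy--Koksma inequality. We write $h_k=\min_eh_e^{(n_k)}$, which tends to infinity.

\begin{lemma}\label{return}
For each large $k$ there is $R_k$ such that, for all $\nu$ and all $z\in I$, there are $r$ and $r'$ in $[h_k,R_k]$ with $|S_r\varphi(z)|\leq C$ and $|S_{r'}\varphi(T^{-r'}z)|\leq C$.
\end{lemma}
{\bf Proof}\\
Write $z=T^ix$ with $x\in I_e^{(n)}$ and $0\leq i<h_e^{(n)}$. If $T_nx\in I_e^{(n)}$, let $x'=T_nx$. Otherwise $T_nx$ is in $I'$, as a point of $[y_1^\xi,y_k^\xi)$ and its preimage are both in $I_\xi^{(n)}$. We then let $x'$ be the first point of its $T'$-orbit in $I_e^{(n)}$, which is reached in at most $R$ steps.

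In both cases $x'=T^rx$, where $h_k\leq r\leq R_k=(R+1)k\max_{e'}h_{e'}^{(n)}$, and $|S_r\varphi(x)|\leq C$ by Lemma \ref{bound}. We conclude by (\ref{distortion}), as
$$S_r\varphi(z)=S_r\varphi(x)+S_i\varphi(x')-S_i\varphi(x).$$
For $r'$ we argue backwards in the same way: either $T_n^{-1}x\in I_e^{(n)}$, or $x$ is in $I'$.\qed\\

\begin{definition}
The {\em profile} of the cylinder $C^\xi$ is the sequence
$$u_\xi(j)=\sum_{0\leq i<j}\varphi_n(y_i^\xi),\qquad 0\leq j\leq k.$$
\end{definition}

For $x\in E_0^\xi$, the sum $\sum_{i<j}\varphi_n(T_n^ix)$ is within $\Theta$ of $u_\xi(j)$. We have $u_\xi(0)=0$, and by Lemma \ref{bound}
\begin{equation}\label{ends}
|u_\xi(k)|\leq C,\qquad |u_\xi(j+1)-u_\xi(j)|\leq C .
\end{equation}
By the definition of $\varphi^\nu$, for $0<j<k$,
\begin{equation}\label{concave}
u_\xi(j+1)-2u_\xi(j)+u_\xi(j-1)=-\Theta\,\nu(\widehat E_{j-1}^\xi).
\end{equation}
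So the profile is concave, and
$$u_\xi(j)=\frac jk\,u_\xi(k)+\Theta\sum_{i=1}^{k-1}\frac{\min(i,j)\,(k-\max(i,j))}{k}\,\nu(\widehat E_{i-1}^\xi).$$
In particular
\begin{equation}\label{green}
-C\leq u_\xi\leq C+\frac{\Theta k}4\,\nu(\widehat C^\xi),\qquad \max u_\xi\geq\frac{\Theta k}5\,\nu(\widehat M^\xi)-C .
\end{equation}

\section{Projective interval exchange transformations}\label{sproj}
\subsection{Weights on a finite orbit}

We keep the notation of Section \ref{sbir}. We fix a sequence $(\xi_k)_{k\geq3}$ in $\{\alpha,\beta\}$ and an integer $K$; the constants will not depend on them, nor on the choices of $N$ and $\eta$ which follow.

Let $x_i=T^i0$. As $\alpha$ is the first letter, each $I'_k$ contains a right neighbourhood of $0$. By minimality and Proposition \ref{good}$(ii)$, we can choose $N\geq K$ such that
\begin{itemize}
\item for each $k\leq K$, the point $x_N$ and at least $R$ of the points $x_i$, $0\leq i<N$, are in $I'_k$;
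\item some $x_{i_*}$ with $0\leq i_*<N$ lies in all the towers $\widehat M_k^{\xi_k}$, $k\leq K$.
\end{itemize}
We take $0<\eta<1/K$ so small that the intervals $J_i=[x_i,x_i+\eta)$, $0\leq i<N$, are disjoint subsets of $I$, and that each of them is contained in, or disjoint from, the tower over each step at each good time $n_k$, $k\leq K$.

Let $\nu_i$ be the normalized Lebesgue measure on $J_i$, let $\nu_*=\nu_{i_*}$, and let $\Delta$ be the simplex spanned by the $\nu_i$. We define a continuous map $\Psi:\Delta\to\Delta$ by $\Psi(\nu)=\sum_ip_i\nu_i$, where the probability vector $(p_i)$ is proportional to
\begin{equation}\label{weights}
\exp\Big(S_i\varphi^\nu(0)+\frac12\varphi^\nu(x_i)\Big).
\end{equation}
The second term is bounded and plays no role in the estimates; it is there to produce M\"obius branches.

\begin{lemma}\label{mass}
Let $\nu\in\Delta$, $\mu=\Psi(\nu)$, and let $k\leq K$ be large. There is $\zeta>0$ such that, at the time $n_k$,
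$$\mu(\widehat E_j^\xi)\asymp\zeta e^{u_\xi(j)}\quad(\xi\in\{\alpha,\beta\},\ 0\leq j<k),\qquad \mu\big(I\setminus(\widehat C^\alpha\cup\widehat C^\beta)\big)\leq C\zeta .$$
\end{lemma}
{\bf Proof}\\
Let $z_0,z_1,\ldots$ be the successive points $x_i$, $i<N$, which lie in $I'$. They form a piece of orbit of $T'$. Let $w_l=\exp S_i\varphi^\nu(0)$ when $z_l=x_i$. By Lemma \ref{bound}, $w_{l+1}\asymp w_l$. Any $R$ consecutive $z_l$ meet $E_0^\xi$, so the sum of the $w_l$ over the $z_l\in E_0^\xi$ is comparable to the sum $Z$ of all the $w_l$.

As $x_0$ and $x_N$ are in $I'$, our piece of orbit is made of complete returns to $I'$. If $z_l\in E_0^\xi$, this return goes once through each tower $\widehat E_j^\xi$. By Lemma \ref{bound}, the sum of the numbers (\ref{weights}) along this tower is comparable to $w_le^{u_\xi(j)}W(0)$. For the other $z_l$, the return goes through one tower, outside the cylinders, with a sum comparable to $w_lW(0)$. We take for $\zeta$ the quotient of $ZW(0)$ by the sum of all the numbers (\ref{weights}).\qed\\

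The next lemma says that a cylinder which holds most of the mass holds all but an exponentially small part of it.

\begin{lemma}\label{boot}
There are constants $c>0$, $0<\varepsilon\leq1/2$ and $k_0$ with the following property. Let $k_0\leq k\leq K$, $\xi=\xi_k$, $\nu\in\Delta$ and $\mu=\Psi(\nu)$. Suppose that
$$\nu=(1-t)\mu+t\nu_*,\qquad 0\leq t\leq1,$$
and that either $t=1$ or $\mu(\widehat C_k^\xi)\geq1-\varepsilon$. Then
$$\max u_\xi\geq2ck\qquad\mbox{and}\qquad\mu(\widehat C_k^\xi)\geq1-e^{-ck}.$$
\end{lemma}
{\bf Proof}\\
Let $u=u_\xi$ and $\bar u=\max u$. We prove first that $\bar u\geq2ck$ for large $k$, with a constant $c$ which does not depend on $\varepsilon$. If $t\geq1/2$, then $\nu(\widehat M_k^\xi)\geq1/2$ and this follows from (\ref{green}).

Suppose $t<1/2$. Then $\nu\geq\mu/2$ and $\mu(\widehat C_k^\xi)\geq1/2$. Let $\varrho=\zeta e^{\bar u}$, and let $j_*$ be an index where $u$ is maximal. On either side of $j_*$, put $q_l=\bar u-u(j_*\pm l)$, for those $l\geq0$ for which this is defined. The sequence $q_l$ is convex and non-decreasing, with $q_0=0$. By (\ref{ends}), (\ref{concave}) and Lemma \ref{mass},
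\begin{equation}\label{liou}
q_{l+1}-2q_l+q_{l-1}\geq c_1\varrho\, e^{-q_l}.
\end{equation}
Let $l_0$ be the largest index with $q_{l_0}\leq1$. Summing (\ref{liou}) twice gives $1\geq c_1e^{-1}\varrho\, l_0(l_0-1)/2$, so $l_0\leq1+C\varrho^{-1/2}$. By convexity, $q_l\geq l/(l_0+1)$ for $l>l_0$. Hence $\sum_le^{-q_l}\leq C(1+\varrho^{-1/2})$. Adding the two sides and using Lemma \ref{mass} again, we get
$$\frac12\leq\mu(\widehat C_k^\xi)\leq C(\varrho+\varrho^{1/2}),$$
and so $\varrho\geq c_2$.

One of the two sides has length at least $k/2$. On this side $q_1\leq C$, so (\ref{liou}) gives $q_2-q_1\geq c_3$. By convexity the last $q_l$ is at least $c_3(k/2-1)$. As $u\geq-C$, we get $\bar u\geq c_3(k/2-1)-C$, which proves our claim.\\

We now choose $\varepsilon=\min(1/2,c/\Theta)$. Let $\xi'$ be the other letter. In all cases $\nu(\widehat C_k^{\xi'})\leq\varepsilon$, so by (\ref{green}) $u_{\xi'}\leq C+ck/4$. As $\mu$ is a probability, Lemma \ref{mass} and (\ref{ends}) give $\zeta\leq Ce^{-\bar u}$. Therefore
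$$1-\mu(\widehat C_k^\xi)\leq C\zeta\,(1+ke^{ck/4})\leq Cke^{-7ck/4},$$
which is at most $e^{-ck}$ for large $k$.\qed\\

We enlarge $k_0$ so that $e^{-ck_0}\leq\varepsilon/2$.

\begin{proposition}\label{fixed}
If $K\geq k_0$, the map $\Psi$ has a fixed point $\nu$ such that, for $k_0\leq k\leq K$,
\begin{equation}\label{conc}
\nu(\widehat C_k^{\xi_k})\geq1-e^{-ck},\qquad\max u_{\xi_k}\geq2ck\ \mbox{ at the time }n_k .
\end{equation}
\end{proposition}
{\bf Proof}\\
For $\nu\in\Delta$, let $D(\nu)$ be the maximum of $1-\Psi(\nu)(\widehat C_k^{\xi_k})$ over $k_0\leq k\leq K$. Let $t(\nu)$ be equal to $0$ if $D(\nu)\leq\varepsilon/2$, to $1$ if $D(\nu)\geq\varepsilon$, and to $2D(\nu)/\varepsilon-1$ in between. By Brouwer's theorem, there is $\nu\in\Delta$ with
$$\nu=(1-t(\nu))\Psi(\nu)+t(\nu)\nu_* .$$
Either $t(\nu)=1$ or $D(\nu)<\varepsilon$. In both cases Lemma \ref{boot} applies to every $k$ between $k_0$ and $K$, and gives $D(\nu)\leq\varepsilon/2$. Thus $t(\nu)=0$ and $\nu=\Psi(\nu)$, and (\ref{conc}) is the conclusion of Lemma \ref{boot}.\qed\\

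\subsection{Passing to the limit}

\begin{proposition}\label{limit}
For each sequence $(\xi_k)$, there are a non-atomic probability measure $m$ of full support and a function $\varphi\in\mathcal C(T)$ such that, if $\Lambda(x)=m[0,x]$,
\begin{itemize}
\item $f=\Lambda\circ T\circ\Lambda^{-1}$ is projective, with $\log Df\circ\Lambda=\varphi$ and boundary $\theta$;
\item the measure $\nu$ proportional to $e^{\varphi/2}m$ and the function $\varphi$ satisfy the estimates of Lemma \ref{bound}, (\ref{green}) and (\ref{conc}) for all $k\geq k_0$.
\end{itemize}
\end{proposition}
{\bf Proof}\\
Let $\nu^K=\sum_{i<N}p_i\nu_i$ be given by Proposition \ref{fixed}, and let $\varphi^K=\varphi^{\nu^K}$. Along a subsequence, $\nu^K$ converges weakly to a probability $\nu$ on $[0,1]$. As $\eta<1/K$, the measures $\sum_ip_i\delta_{x_i}$ have the same limit; here $\delta_x$ is the Dirac mass at $x$.

We show that $\nu$ has no atom. Given an integer $q$, choose $q$ large values of $k$ for which the intervals $[h_k,R_k]$ of Lemma \ref{return} are disjoint, and let $R^*$ be the largest of these $R_k$. Since $T$ is a piecewise translation without periodic point, there is $\eta_0>0$ such that $|T^rx-x|\geq\eta_0$ for all $x$ and $1\leq r\leq R^*$. So the visits of the $x_i$ to an interval $J$ of length less than $\eta_0$ are more than $R^*$ apart.

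Suppose $N>2R^*$. To each visit $i<N$, Lemma \ref{return}, used forwards or backwards, associates $q$ distinct indices $i'$ in $[0,N)$ with $|i'-i|\leq R^*$ and $p_{i'}\asymp p_i$. Each $i'$ is associated to at most two visits. Thus
$$\sum_{x_i\in J}p_i\leq C/q .$$
As $q$ is arbitrary, $\nu$ has no atom, and $\max_ip_i\to0$.

It follows that $\psi_{\nu^K}\to\psi_\nu$ uniformly. The vectors $\varphi^K-\psi_{\nu^K}\in\R^\A$ are bounded. So, along a further subsequence, $\varphi^K$ converges uniformly to a function $\varphi$ with $\varphi-\psi_\nu\in\R^\A$ and $\partial\varphi=\theta$. For each $k$, the estimates of Lemma \ref{bound}, (\ref{green}) and (\ref{conc}) involve only finite Birkhoff sums and measures of finite unions of intervals. Hence they pass to the limit.\\

Let $m^K=\sum_{i<N}p'_i\delta_{x_i}$ be the probability with $p'_i$ proportional to $\exp S_i\varphi^K(0)$. By (\ref{weights}), and because $\nu^K=\Psi(\nu^K)$, the measures $m^K$ converge to $m=Z^{-1}e^{-\varphi/2}\nu$, where $Z$ is the normalizing constant. We have $p'_{i+1}=p'_i\exp\varphi^K(x_i)$ and $\max_ip'_i\to0$. So for every continuous function $G$,
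$$\int(G\circ T)\,e^{\varphi^K}dm^K-\int G\,dm^K\longrightarrow0 .$$
As $m$ has no atom, we get $\int(G\circ T)e^\varphi\,dm=\int G\,dm$, that is
\begin{equation}\label{conf}
m(TE)=\int_Ee^\varphi\,dm\qquad\mbox{for every Borel set }E.
\end{equation}
By minimality, finitely many iterates of any interval cover $I$, so (\ref{conf}) shows that $m$ has full support. Thus $\Lambda$ is a homeomorphism.

By (\ref{conf}), each branch of $f$ is of class $C^1$ with $Df\circ\Lambda=e^\varphi$, so the boundary of $f$ is $\theta$. On each $I_e$, as $\varphi$ is continuous and monotone,
$$d(e^{-\varphi/2})=\frac\Theta2\,e^{-\varphi/2}\,d\nu=\frac{\Theta Z}2\,dm .$$
Therefore $(Df)^{-1/2}$ is affine on each defining interval of $f$, which means that the branches are M\"obius maps.\qed\\

Recall that $h$ is {\em singular} if $Dh=0$ almost everywhere, and {\em quasi-symmetric} if the images of any two adjacent intervals of equal length have lengths in a bounded ratio.

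\begin{theorem}\label{main}
Let $\pi$ be irreducible, of genus $g\geq2$. For almost every $\lambda$, the standard interval exchange transformation $T=(\pi,\lambda)$ has the following property. For every vector $\theta$ indexed by the singularities and with non-zero sum, there is a family, with the cardinality of the continuum, of projective interval exchange transformations such that
\begin{itemize}
\item[$(i)$] each of them is conjugate to $T$, thus is minimal with language $L(T)$, and has boundary $\theta$;
\item[$(ii)$] the unique conjugacy between two distinct members $f$ and $f'$ is singular, and is not quasi-symmetric;
\item[$(iii)$] for such $f$ and $f'$, there is a letter whose interval fills, along a sequence of times of the Rauzy--Veech induction, a proportion tending to $1$ of the domain of the induced map of $f$, and a proportion tending to $0$ of the domain of the induced map of $f'$.
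\end{itemize}
\end{theorem}
{\bf Proof}\\
Suppose first $\Theta>0$, and take $T$ as in Proposition \ref{good}; this condition does not depend on $\theta$. Each class of sequences $(\xi_k)$ which agree for large $k$ is countable. So there is a continuum of sequences, any two of which differ infinitely often. Proposition \ref{limit} associates to each of them a map satisfying $(i)$.

Let $f$ and $f'$ come from two of these sequences; we put primes on the objects attached to $f'$. Exchanging their roles if needed, we have $\xi_k=\alpha$ and $\xi'_k=\beta$ for infinitely many $k$, and we consider only these $k$. The properties $(ii)$ and $(iii)$ are not affected by this exchange: for $(iii)$, we shall see that either letter can be used.

As $\varphi$ and $\varphi'$ (which now denotes the function attached to $f'$) are bounded, (\ref{conc}) gives
\begin{equation}\label{sing}
m(\widehat C_k^\alpha)\geq1-Ce^{-ck},\qquad m'(\widehat C_k^\beta)\geq1-Ce^{-ck}.
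\end{equation}
These two towers are disjoint, so by the Borel--Cantelli lemma $m$ and $m'$ are mutually singular. Hence the conjugacy $h=\Lambda'\circ\Lambda^{-1}$ is singular.

By (\ref{conf}), $m(E_j^\beta)\asymp e^{u_\beta(j)}m(E_0^\beta)$, and similarly for $m'$. For $f$, the profile $u_\beta$ is bounded, by (\ref{green}) and (\ref{conc}). For $f'$, its maximum is at least $2ck$. Thus
$$m(C_k^\beta)\leq Ck\,m(E_0^\beta),\qquad m'(C_k^\beta)\geq C^{-1}e^{2ck}\,m'(E_0^\beta).$$
If $h$ were quasi-symmetric, doubling an interval would multiply the length of its image by a bounded factor. After $O(\log k)$ doublings of $\Lambda(E_0^\beta)$, we would get $m'(C_k^\beta)\leq k^{O(1)}m'(E_0^\beta)$, a contradiction. This proves $(ii)$.

By (\ref{conf}) again, $m(\widehat E)=\int_EW\,dm$ for every $E$ contained in a defining interval of $T_{n_k}$, and $W$ is comparable to a constant by Lemma \ref{bound}. So (\ref{sing}) implies that the proportion of $I_\alpha^{(n_k)}$ in $I^{(n_k)}$ tends to $1$ for $m$, and that the proportion of $I_\beta^{(n_k)}$ tends to $1$ for $m'$. This proves $(iii)$. As $\varphi_{n_k}$ and $\varphi'_{n_k}$ are bounded, the same is true of the images of these intervals by $T_{n_k}$.\\

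If $\Theta<0$, we apply the above to $T^{-1}$ and $-\theta$, and take the inverses of the maps obtained. Indeed, inversion exchanges the two orders and changes the sign of the boundary. It preserves the genus, the singularities, the Lebesgue measure on length vectors, the conjugacies and the domains of the induced maps.\qed\\

\section{Consequences and questions}
\subsection{Genus two}

We say that $(T,\theta)$ is {\em rigid} if any two generalized interval exchange transformations of class $C^3$ which are conjugate to $T$ and have boundary $\theta$ are conjugate by a $C^1$ diffeomorphism. The main theorem of \cite{bt}, whose hypothesis on renormalizations is provided by \cite{gu} for four or five intervals (see \cite{bt}, Section 1.2), states that for almost every such $T$, the pair $(T,\theta)$ is rigid whenever the sum of $\theta$ is zero. With Theorem \ref{main}, we get a complete answer in this case.

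\begin{corollary}\label{two}
For almost every standard interval exchange transformation $T$ of genus two on four or five intervals, and for every $\theta$, the pair $(T,\theta)$ is rigid if and only if the sum of the coordinates of $\theta$ is zero.
\end{corollary}

\begin{example}\label{ex}
Let $<_A$ be the reverse of $<_D$, on $d=2g$ letters. There is only one singularity, and the boundary is a real number, the opposite of the mean nonlinearity. For $d=2$ we get the circle maps with at most one break, which are typically rigid for every value of this number \cite{her} \cite{kkm}. For $d=4,6,\ldots$, typically, no non-zero value is rigid.
\end{example}

\subsection{Small boundaries}

\begin{remark}\label{small}
The maps of Theorem \ref{main} converge to $T$ when $\theta\to0$. Indeed, $\sup|\varphi^\nu|=O(|\theta|)$ by the definition of $\varphi^\nu$, so $Df\to1$ uniformly. A short interval has many disjoint iterates, which by (\ref{conf}) have almost the same measure. So every weak limit of the measures $m$ is non-atomic and invariant, and by unique ergodicity it is the Lebesgue measure. Thus $\Lambda$ tends to the identity, and the M\"obius branches of $f$ tend to the translations of $T$. In particular, in genus two, the rigidity proved in \cite{gu} for zero boundary does not extend to any neighbourhood of $T$.
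\end{remark}

\subsection{Questions}

The hypothesis $g\geq2$ is used through the isotropic plane $\Gamma$, which allows the two profiles to have bounded ends independently of each other. The hypothesis $\Theta\neq0$ is what makes the profiles concave. Our argument says nothing when one of them fails.

We have made a choice only at a sparse sequence of times, and only between two cylinders.

\begin{question}
For a typical $T$ and $\Theta\neq0$, can the $C^1$ classes with language $L(T)$ and boundary $\theta$ be described by a symbolic system, in which the cylinders carrying the mass are recorded at every scale?
\end{question}

\begin{question}
Can the conjugacy between two smooth minimal maps with the same typical language and the same boundary fail to be H\"older continuous in genus $g\geq 2$?
\end{question}

\end{document}
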